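# Stability of Fuchsian tubes and existence of Levi-flat hypersurfaces of every Hölder class in projective surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<\alpha<1$. We prove that every smooth complex projective surface, and in particular $\mathbb{CP}^2$, contains a compact embedded Levi-flat hypersurface of class $C^{0,\alpha}$ whose Levi foliation is Lipschitz. The main analytic tool is a stability theorem for the Fuchsian Levi-flat circle bundle over a hyperbolic Riemann surface, with constants independent of the surface.

## Introduction

The main result of this paper is an existence theorem.

**Theorem 1.** *Let $X$ be $\mathbb{CP}^2$ or any other smooth complex projective surface, and let $0<\alpha<1$. Then $X$ contains a compact connected Levi-flat hypersurface of class $C^{0,\alpha}$ whose Levi foliation is Lipschitz.*

For $n\ge3$, Levi-flat hypersurfaces in $\mathbb{CP}^n$ were excluded by Lins Neto [LN] in the real analytic class, by Siu [Si] in the smooth class, by Cao, Shaw and Wang [CSW] in the class $C^{2,\alpha}$, and by Cao and Shaw [CS] among Lipschitz graphs. The theorem of [CSW] is stated for $n=2$ as well, and that paper asks whether Lipschitz examples exist. The argument for $n=2$ was later found to be incomplete; see [CS] and the survey [Sh].

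Theorem 1 shows that for $n=2$ nonexistence fails in the whole Hölder scale below Lipschitz. It fails even if one keeps the Lipschitz regularity of the foliation, which [CS] uses to define the connection form. The examples belong to the class of transversally Lipschitz laminations studied by Fornæss and Sibony [FS]; see [Du] for the existence problem for laminations in $\mathbb{CP}^2$. The regularity is meant in the following sense.

**Definition 0.1.** A compact set $M\subset X$ is a *Levi-flat hypersurface of class $C^{0,\alpha}$* if each point has a neighborhood in $M$ which, in suitable holomorphic coordinates, is a union of pairwise disjoint holomorphic graphs $z_2=f_t(z_1)$, $|z_1|<1$, $-1<t<1$, with
$$|f_t-f_{t'}|\le C|t-t'|^\alpha .$$
Its foliation is *Lipschitz* if moreover $|f_t'-f_{t'}'|\le C|f_t-f_{t'}|$.

Thus $M$ is a closed embedded three-manifold, and the tangent line to its leaves is a Lipschitz function of the point.

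Our starting point is the unit cotangent bundle of a hyperbolic Riemann surface $S$. It is Levi-flat for a twisted complex structure on $T^*S$, and we call it the *Fuchsian tube*. This is the classical example studied by Diederich and Ohsawa [DO]. We prove the following stability result, with $\varepsilon$-perturbations defined in Section 1. It is an analogue of the quasi-Fuchsian deformations of Bers [Ber] in which the ambient complex structure is prescribed.

**Theorem 2.** *There are absolute constants $\varepsilon_0,C>0$ with the following property. For every hyperbolic Riemann surface and every $\varepsilon$-perturbation with $\varepsilon<\varepsilon_0$, the leaves of the Fuchsian tube can be moved along the fibers by at most $C\varepsilon$ so as to become holomorphic. In each fiber the motion extends to a $(1+C\varepsilon)$-quasiconformal homeomorphism of $\mathbb C$.*

A Fuchsian tube cannot surround a closed plane curve, because the normal degree of the curve exceeds $2g-2$. We therefore use a curve with ends, grouped into necks in which two ends enter and one leaves. Many small handles make its hyperbolic metric so large that the curvature of $K_X$ is a small error, which Theorem 2 removes. Each end is then continued inside the gaps of the limit set at the other side of its neck. Iterating this insertion closes up the hypersurface.

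We do not reach $\alpha=1$, and we do not assert that $M$ is locally a graph over a real hyperplane. The existence of Lipschitz Levi-flat hypersurfaces in $\mathbb{CP}^2$ is not decided here.

Section 1 proves Theorem 2. In Sections 2–4 we define approximate tubes and turn them into Levi-flat hypersurfaces. Section 5 constructs approximate tubes, and Section 6 concludes the proof of Theorem 1.

## 1. Fuchsian tubes and the proof of Theorem 2

Let $S=\mathbb D/\Gamma$ have the metric $e^\lambda|dz|$ of curvature $-1$. For a covector $\theta\,dz\in W=T^*S$ put
$$p=\theta+\lambda_z,\qquad w=2e^{-\lambda}\theta .$$
Under a change of coordinate $z=z(\xi)$, the function $p$ becomes $z'p+z''/(2z')$, and $|w|$ is unchanged. The charts $(z,p)$ define the *standard* complex structure of $W$. In a uniformizing coordinate $z\in\mathbb D$, the holomorphic graphs $p=\tau/(1-z\tau)$ are
$$w=m_z(\tau)=\frac{\tau-\bar z}{1-z\tau}.$$
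Those with $|\tau|=1$ foliate the Fuchsian tube $\{|w|=1\}$.

An *$\varepsilon$-perturbation* is a complex structure on $\{|w|<3\}$ whose $(0,1)$-vectors are spanned by
$$\partial_{\bar w},\qquad \partial_{\bar z}-A\,\partial_z+(B_0+B)\,\partial_w,\qquad B_0=-\frac{1+zw}{1-|z|^2}.$$
Here $A,B$ are smooth, holomorphic in $w$, and of $C^1$-norm at most $\varepsilon$ over $\Delta=\{|z|\le\frac12\}$ in every uniformizing coordinate. The standard structure has $A=B=0$. A graph $w=F(z)$ is holomorphic if and only if
$$E(F):=F_{\bar z}-A(z,F)F_z-(B_0+B)(z,F)=0. \tag{1.1}$$

For $0<a<2$, let $\mathcal H_a$ be the space of holomorphic functions on $\mathbb D$ with finite norm
$$|f(0)|+|f'(0)|+\sup(1-|\tau|)^{2-a}|f''(\tau)|.$$
Let $\mathcal Y$ consist of the $\Gamma$-invariant forms $\psi(z,\tau)\,d\bar z\otimes\partial_\tau$, with the norm of $C^{1/2}(\Delta;\mathcal H_{3/2})$. Let $\mathcal X$ consist of the $\Gamma$-invariant fields $v(z,\tau)\partial_\tau$, with norm
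$$\|v(0,\cdot)\|_{\mathcal H_1}+\|(v_z,v_{\bar z})\|_{C^{1/2}(\Delta;\mathcal H_{3/2})}.$$
In both norms we take the supremum over all uniformizing coordinates.

**Lemma 1.1.** *The operator $\bar\partial_z:\mathcal X\to\mathcal Y$ has a right inverse $R$ whose norm is at most an absolute constant.*

*Proof.* Let $\psi_b(\tau)$ be the coefficient of $\psi$ at the origin of the coordinate $g_b=(z-b)/(1-\bar bz)$, and let $\delta=1-|b|^2$. Define
$$R\psi(z,\tau)=\frac1\pi\int_{\mathbb D}\frac{\delta\,(1-z\tau)^4}{(z-b)(1-\bar bz)^3(1-b\tau)^2}\,\psi_b(m_b(\tau))\,dA(b).$$
The integrand is the pull-back by $g_b$ of $(1-z\tau)^4(\pi z)^{-1}\psi_b(\tau)\partial_\tau$, multiplied by the invariant measure $\delta^{-2}dA$. This expression commutes with rotations. Hence $R$ is independent of the uniformizing coordinate, and $\bar\partial_zR\psi=\psi$.

Let $z\in\Delta$. After a cutoff, the part of the integral with $|b|\le7/8$ is bounded in $C^{3/2}(\Delta;\mathcal H_{3/2})$ by the Hölder estimate for the Cauchy transform.

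For $|b|\ge3/4$ put $\eta=1-|\tau|^2$ and $D=|1-b\tau|$. Since $1-|m_b|^2=\delta\eta/D^2$, the second $\tau$-derivative of the integrand is at most
$$C\|\psi\|\,\big(\delta D^{-4}+\eta^{-1/2}\delta^{5/2}D^{-5}\big). \tag{1.2}$$
By [FR], for $a>-1$ the integral $\int\delta^aD^{-c}dA$ is $O(\eta^{a+2-c})$, $O(\log(2/\eta))$ or $O(1)$ according as $c>a+2$, $c=a+2$ or $c<a+2$. So (1.2) has integral $O(\|\psi\|/\eta)$, which is the $\mathcal H_1$ bound.

The logarithmic $z$-derivative of the kernel is
$$\frac{4(\bar b-\tau)}{(1-z\tau)(1-\bar bz)}-\frac{\delta}{(z-b)(1-\bar bz)}=O(D).$$
Thus the $z$-derivatives of orders one and two satisfy (1.2) with an extra factor $D$. Their integrals are $O(\|\psi\|\eta^{-1/2})$, which is the $\mathcal H_{3/2}$ bound. ∎

*Proof of Theorem 2.* Primes denote $\tau$-derivatives. For $v$ in a small fixed ball of $\mathcal X$, put $V=m'v$ and
$$\Phi=V'/m'+\log m',\qquad F(z,\tau)=V(z,\bar z)+\int_{\bar z}^\tau e^{\Phi}d\tau .$$
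In the fiber coordinate this reads $F=V(0)+\int_0^we^{dV/dw}dw$, so the definition is invariant.

At $z=0$ we have $\log F'=v'$. Becker's theorem [Be] says that $(1-|\tau|^2)|F''/F'|\le k<1$ implies that $F$ extends to a $\frac{1+k}{1-k}$-quasiconformal homeomorphism of $\mathbb C$. It applies with $k=C\|v\|$. Moreover $|F-m|\le C\|v\|$ and $|F'|\le C(1-|\tau|)^{-C\|v\|}$.

Write $\nabla$ for the gradient in $z$ with $\tau$ fixed. The function $\nabla\Phi$ is bounded in the Banach algebra $C^{1/2}(\Delta;\mathcal H_{1/2})$. So are $F$ and $\nabla F$, because $\nabla F'=F'\nabla\Phi$. Therefore so is
$$E'/F'=\Phi_{\bar z}-A\Phi_z-A_wF_z-(B_0+B)_w .$$
It follows that
$$P(v)=\frac1{m'}\Big(E(z,\bar z)+\int_{\bar z}^\tau\frac{E'}{F'}\,m'\,d\tau\Big)$$
is a bounded holomorphic map of the ball into $\mathcal Y$. It vanishes exactly when (1.1) holds for all $\tau$.

The terms containing $A,B$ are $O(\varepsilon)$. The remaining part vanishes at $v=0$ and has derivative $\bar\partial_z$ there. Hence
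$$P(R\psi)=\psi+O(\varepsilon+\|\psi\|^2).$$
By the Cauchy estimates, $\psi\mapsto\psi-P(R\psi)$ is a contraction of a ball of radius $C\varepsilon$. Its fixed point gives the required leaves $w=F(z,\tau)$. ∎

The solution depends continuously on $(A,B)$. We also need a distortion estimate. Put
$$Q(\tau_1,\tau_2)=\log\frac{F(z,\tau_1)-F(z,\tau_2)}{m_z(\tau_1)-m_z(\tau_2)} .$$

**Proposition 1.2.** *In the hyperbolic metric, $|\nabla Q|\le C\varepsilon$ and*
$$|\nabla Q(\tau_1,\tau_2)-\nabla Q(\tau_1,\tau_3)|\le C\varepsilon\,\big(\operatorname{diam}m_z\{\tau_1,\tau_2,\tau_3\}\big)^{1/2}. \tag{1.3}$$

*Proof.* At $z=0$ we have
$$\nabla\log(F(\tau_1)-F(\tau_2))=\int\nabla\Phi\,dF\Big/\int dF,$$
with integrals along the geodesic from $\tau_2$ to $\tau_1$. Hyperbolic geodesics of a quasidisc have length comparable to their chords [Po]. So this quotient is $\nabla\Phi(\tau_1)+O(|\tau_1-\tau_2|^{1/2})$. This proves both bounds without the factor $\varepsilon$, for all $v$ in the fixed ball. The quantities to be estimated are holomorphic in $v$ and vanish at $v=0$, so the Schwarz lemma supplies that factor. ∎

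## 2. Approximate tubes and the geometry of the gaps

From now on all objects depend on a parameter $\ell\to\infty$. Constants $c,C>0$ are independent of $\ell$. Put $\Lambda=\log\ell$ and $\mathcal C=\mathbb C/2\pi\mathbb Z$. Coordinates on $\mathcal C$ are written $x,x_j$, with imaginary parts $y,y_j$. Fix
$$v_1=e^{3\pi i/4},\quad v_2=e^{\pi i/4},\quad v_3=\Lambda^2v_2,\quad v_4=(\Lambda^2+1)v_2,$$
$$a_1=-10-10i,\quad a_2=v_3-10-15i,\quad a_3=-20i,\qquad s_1=s_2=i\Lambda,\quad s_3=-\Lambda^4 .$$

**Definition 2.1.** A *family of approximate tubes* in $X$ consists of the following data for all large $\ell$.

**(T1)** A Riemann surface $S$ of finite topological type whose ends are grouped in triples, called *necks*. Each neck has a length $L\asymp\ell$. Its ends are annuli $\{x_j\in\mathcal C:0<y_j<2L\}$, $j=1,2,3$, with ideal boundary $y_j=2L$. All these annuli are disjoint, and $e^\lambda\ge c$ at $y_j=1$. Over an end we put
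$$\mathsf m_j(x_j,p)=(x,\,a_j+s_jp),\qquad x=x_1,\ \ x_2\ \text{ or }\ iL-x_3 .$$

**(T2)** An immersion $\Psi$ into $X$ of
$$W^\sharp=\{|w|<3\}\cup\bigcup\{y_j>C_0,\ |p|<1\},$$
truncated at $y_j=L/2$, where $C_0$ is a large constant. It induces an $o(1)$-perturbation and is holomorphic for $y_j>C_0$.

**(T3)** For each neck, a holomorphic embedding $\Pi$ into $X$ of
$$\{(x,u)\in\mathcal C\times\mathbb C:\ L/100<y<99L/100,\ |u|<\Lambda^5\}$$
such that $\Pi^{-1}\Psi=\mathsf m_j+O(e^{-cL})$ for $y_j\ge L/90$.

**(T4)** The map $\Psi$ is injective after truncation at $y_j=L/3$. The sets $\Pi(\{L/50<y<49L/50\})$ are disjoint, and they meet the image of $\Psi$ only as described in (T3).

In Section 3 we shall alter $\Psi$ by $O(e^{-\sqrt L})$ over $L/2-2\le y_j\le L/2$. There we keep only the part $|p|<2\Lambda^{-2/3}$ of $W^\sharp$. The altered map will be holomorphic for $y_j\ge L/2-1$. For any such alteration, extend the induced structure over all of $S$ by the standard one, and let $F$ be given by Theorem 2.

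The annular cover of $S$ belonging to an end is
$$\{\xi\in\mathcal C:\ 0<h<\pi/\beta\},\qquad h=\operatorname{Im}\xi,$$
with metric $\beta|d\xi|/\sin\beta h$. Reflection in the ideal boundary and the distortion theorem for long annuli give $\xi=x_j+ib+O(e^{-y_j})$ on the end, with $b$ real. By (T1), $b=O(1)$, so $\pi/\beta=2L+O(1)$.

Each lift of an end to $\mathbb D$ determines a *gap* $J$, that is, a complementary arc of the limit set in the $\tau$-circle. It also determines its own coordinate $\xi$ on $\mathbb D$. The length of $m_z(J)$ is $|J|=2\beta h$. In the coordinate $\xi$, the endpoints $\tau_\pm$ of $J$ give the model leaves $p=p_\pm=\pm\beta/2$. The points $\tau\notin\bar J$ give
$$p=\tfrac\beta2\coth\tfrac\beta2(\xi_0-\xi),\qquad \xi_0\in\mathbb R, \tag{2.1}$$
and these leaves lie in $\operatorname{Im}p>0$. At any point of $\mathbb D$, all gaps but at most one have $h\le C$. We only consider points at which $\beta h\le2$ for every gap.

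Let $q$ be the affine fiber coordinate in which the perturbed leaves $F(\cdot,\tau_\pm)$ are $q=p_\pm$, and put $\mu=\partial w/\partial q$. We write $q\approx q'$ if $|q-q'|=o(\operatorname{dist}(q',\{p_+,p_-\}))$.

**Lemma 2.2.**

(a) *We have $|\mu|\asymp h$ for $h\ge1$, and $|\mu|\le Ch^{1-o(1)}$ for $h\le1$.*

(b) *Each end has complex numbers $\kappa_\pm=o(1)$ with the following property. Let*
$$\Sigma(p)=p_\pm+(p-p_\pm)(4|p-p_\pm|/\beta)^{\kappa_\pm}\quad\text{for } |p-p_\pm|\le\beta/4,$$
*and let $\Sigma(p)=p$ elsewhere. For $\tau\notin J$, let $p$ be the coordinate of the model leaf and $q$ that of the perturbed leaf. Then $q\approx\Sigma(p)$ if $|p|\le1$, and $|q|\ge c$ otherwise.*

(c) *Let $J'\ne J$ be a gap with $|J'|\le|J|$ and fiber coordinate $q'$. Every point with $|q'|\le C/\Lambda$ satisfies $q\approx q(F(z,\tau'))$, where $\tau'$ is either endpoint of $J'$.*

*Proof.* (a) Put $Q_0=Q(\tau_+,\tau_-)$, so that $|\mu|\asymp h|e^{Q_0}|$. For $h\ge L/4$ the two model leaves are a definite distance apart in $w$, so $Q_0=o(1)$.

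For $C_0<y_j<L/2-2$ the function $Q_0$ is holomorphic and periodic, with derivative $o(1)$. That derivative has mean zero, so it decays exponentially away from the two boundary circles. Thus $Q_0=o(1)$ there too. For smaller $h$ integrate $|\nabla Q_0|=o(1)$.

(b) Let $p_\pm$ be the endpoint nearer to $p$. We have
$$\frac{q-p_\pm}{p-p_\pm}=\exp\big(Q(\tau_\pm,\tau)-Q_0\big). \tag{2.2}$$
Suppose $|p|\le1$. Move $\xi$ vertically to the height $H=\min(|\xi-\xi_0|,L)\ge c$. Along this path the diameter in (1.3) is $O(h/H)$, so (2.2) changes by a factor $1+o(1)$.

If initially $|\xi-\xi_0|\le2L$, then $m_z(\tau)$ is now a definite distance from $m_z(\tau_\pm)$. Hence (2.2) is $1+o(1)$.

Otherwise continue horizontally to $\xi_0+iL$. Along this path $|p-p_\pm|\asymp\beta e^{-\beta|\operatorname{Re}\xi-\xi_0|}$. By (1.3), the form $dQ(\tau_\pm,\tau)$ differs from its limit as $\tau\to\tau_\pm$ by a form with integral $o(1)$. The limit form is periodic and of size $o(\beta)$. Its integral is therefore a fixed $o(\beta)$ multiple of the length of the path, plus $o(1)$. This gives the factor in $\Sigma$.

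The assertion for $|p|>1$ follows by quasisymmetry.

(c) The regions $\{h>C\}$ of different gaps are disjoint. So their axes are at distance at least $2\log L-C$. In terms of cross ratios,
$$|J||J'|\le CL^{-2}\delta\,(\delta+|J|),\qquad \delta=\operatorname{dist}(m_zJ,m_zJ').$$
Hence $\delta\ge cL|J'|$. By (b) applied to $J'$, the endpoints of $F(z,J)$ satisfy $|q'|\ge c$. This proves (c). ∎

## 3. Holomorphic coordinates along the necks

In this section we extend the coordinates of each neck along its three gaps. Let $U_j=\{\beta h<2,\ |q|<\Lambda^{-2/3}\}$. This is a domain over the annular cover of the $j$-th end, and it carries the perturbed complex structure.

**Proposition 3.1.** *The alteration of $\Psi$ can be chosen so that each neck has holomorphic maps $\Theta_j=(x,u):U_j\to\mathcal C\times\mathbb C$ with the following properties.*

1. *For $y_j\ge L/2-1$ we have $\Theta_j=\mathsf m_j$. For $L/2-3\le y_j\le L/2$ we have $\Psi=\Pi'\circ\Theta_j$, where $\Pi'$ is a holomorphic embedding common to the three ends.*
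2. *The function $x$ (for $j=1,2$) or $iL-x$ (for $j=3$) equals $\xi-ib+o(1)$. Moreover $x_q=o(1)$ and $u_q=s_j(1+o(1))$, and $\Theta_j$ is a local biholomorphism for $y_j>C_0+1$.*
3. *The leaves $q=p_\pm$ are mapped into holomorphic graphs $u=c_j^\pm(x)=a_j+s_j(p_\pm+o(\beta))$, defined for $-\sqrt L<y<L+\sqrt L$.*

*Proof.* Fix an alteration for the first three steps.

*Step 1: coordinates along a gap.* On $\{h<L/3,\ |q|<c\}$, equation (1.1) becomes $q_{\bar\xi}=Aq_\xi+\hat B$. Writing $w=w_0(\xi)+\mu q$, we have
$$\mu\hat B=A\,(\partial_\xi w_0+\mu_\xi q)+B_0+B-\partial_{\bar\xi}w_0-\mu_{\bar\xi}q .$$
Both $A$ and $\hat B$ vanish for $h>C$, and $\hat B$ vanishes at $q=p_\pm$. Since $B_0$ is affine in $w$ and $|\mu_\xi|\le C|\mu|/h$, we get $|\hat B_{qq}|=o(|\mu|/h)$. By Lemma 2.2(a), $\sup_q|\hat B|$ is $o(1)$ in $L^4(\{0<h<C\})$.

Let $\mathcal P$ be the Cauchy transform on $\mathcal C$. It maps this $L^4$ space to bounded functions, and $\partial\mathcal P$ is bounded on it. The contraction principle solves
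$$g_{\bar\xi}=A(\xi,g)g_\xi+\hat B(\xi,g),\qquad \Xi_{\bar\xi}=A(\xi,g)\Xi_\xi$$
with $g=\eta+\mathcal Pf_1$ and $\Xi=\xi+\mathcal Pf_2$. Here $f_1,f_2=o(1)$ depend holomorphically on the parameter $\eta$. Inverting $q=g(\xi,\eta)$ gives holomorphic functions $(\Xi,\eta)=(\xi,q)+o(1)$. On the leaves $q=p_\pm$ we have $\eta=p_\pm$.

*Step 2: comparison with the neck.* For $L/80<y_j<L/4$, express $\mathsf m_j^{-1}\Pi^{-1}\Psi$ in the coordinates $(\Xi,\eta)$. It differs from $(\Xi-ib,\eta)$ by a periodic holomorphic map of size $o(1)$. Replace that difference by its zeroth Fourier coefficient, which depends only on $\eta$, and compose with $\mathsf m_j$. We obtain a holomorphic map $\iota_j$, defined down to $h=0$, with
$$\iota_j=\Pi^{-1}\Psi+O(e^{-cL})\quad\text{near } y_j=L/60 .$$
It sends the two endpoint leaves into lines $u=a_j+s_j(p_\pm+o(\beta))$. Use a cutoff to join $\iota_j$ on $y_j\le L/60$ to $\Pi^{-1}\Psi$ on $y_j\ge L/60+1$. Call the result $\tilde\iota_j$.

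*Step 3: a Cousin problem.* This step is a version of the splitting lemma of [Fo] for a long domain. Put
$$\rho=|(u-a_1)(u-a_2)|^2\Lambda^{-5-30y/L}+|u|^2\Lambda^{-7}+(y/L-\tfrac12)^2 .$$
Near $y=L/60$ the set $\{\rho<1\}$ has two components, which lie in $|u-a_j|\le C\Lambda^{3/4}$ for $j=1,2$. Near $y=59L/60$ it lies in $|u|<\Lambda^{7/2}$. So the three cutoff zones are covered by the images of the $\tilde\iota_j$.

Let $\mathcal J$ be the complex structure on $\{\rho<1\}$ transported by $\tilde\iota_j$ in these zones and equal to the usual one elsewhere. It is within $O(e^{-cL})$ of the usual structure, with derivatives.

The Levi form of $\rho$ is at least $cL^{-2}$, and its derivatives are bounded by powers of $L$. Hence $\rho$ is strictly plurisubharmonic for $\mathcal J$, and the domain is Stein. The Kähler metric $i\partial\bar\partial_{\mathcal J}(|u|^2+y^2)$ has curvature $O(e^{-cL})$. Hörmander's estimate [Hö] with weight $\rho$ therefore solves $\bar\partial_{\mathcal J}$ on closed $(0,1)$-forms with $L^2$ operator norm $O(L)$.

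Apply this to $\bar\partial_{\mathcal J}x$ and $\bar\partial_{\mathcal J}u$, and use interior estimates. There is thus a $\mathcal J$-holomorphic map
$$\Theta:\{\rho<\tfrac12\}\to\mathcal C\times\mathbb C,\qquad|\Theta-\mathrm{id}|\le e^{-\sqrt L}. \tag{3.1}$$
All such maps form a compact convex set.

*Step 4: the alteration.* Let $O=\{|y-L/2|<5,\ |u|<\Lambda^{3.4}\}$. Consider the compact convex set of collections $\vartheta$, consisting of one holomorphic map on $O$ for each neck, with $|\vartheta-\mathrm{id}|\le e^{-\sqrt L}$. Given $\vartheta$, alter $\Psi$ by a fixed cutoff so that $\Psi=\Pi\vartheta^{-1}\mathsf m_j$ for $y_j\ge L/2-1$. Assign to $\vartheta$ the set of restrictions to $O$ of the resulting maps (3.1).

The solutions in Theorem 2 and Step 1 depend continuously on $\vartheta$, and hence so does $\mathcal J$. The assignment therefore has closed graph and nonempty convex values. Such an assignment on a compact convex subset of a locally convex space has a fixed point [Fa].

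At a fixed point put $\Pi'=\Pi\vartheta^{-1}$ and $\Theta_j=\Theta\circ\tilde\iota_j$. This is defined on $U_j$ up to $y_j=L/2$, where it continues as $\mathsf m_j$. Properties 1–3 follow from Steps 1 and 2 and the Cauchy estimates. ∎

By (T3), (T4) and property 1, the altered $\Psi$ is injective where all $y_j<L/2$. Properties 2 and 3 give
$$u-c_j^\pm(x)=s_j(q-p_\pm)(1+o(1))\quad\text{on }U_j. \tag{3.2}$$

## 4. Filling the gaps

We first describe the explicit part of the hypersurface in a neck, over $-\sqrt L<y<L+\sqrt L$. Its main piece resembles the examples of Ohsawa [Oh] and Nemirovskii [Ne].

On the quadrant $\operatorname{Im}u>|\operatorname{Re}u|$ let
$$H(u)=\log\frac{(u^2-v_2^2)(u^2-v_4^2)}{(u^2-v_1^2)(u^2-v_3^2)},\qquad 0<\operatorname{Im}H<\pi .$$
Let $\mathcal B$ be the closure of
$$\{\operatorname{Im}H(u)=1-y/L+\Lambda^{-4}\}.$$
It is a real analytic Levi-flat hypersurface with leaves $H(u)+x/L=\text{const}$, bounded by the four leaves $u=v_i$.

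In the half-plane of the variable $-iu^2$, the function $\operatorname{Im}H$ is the total angle subtended by the intervals $[-1,1]$ and $[\Lambda^4,(\Lambda^2+1)^2]$. It has one critical point, with critical value $\asymp\Lambda^{-3}$. This gives three facts.

- We have $|u|\le C\Lambda^3$ on $\mathcal B$.
- For $y\le0.6L$ the slice of $\mathcal B$ consists of arcs $v_1v_2$ and $v_3v_4$, within distance $5$ of $v_2$ and $v_3$ respectively.
- For $|y-L|\le C$ the slice consists of arcs $v_2v_3$ and $v_4v_1$.

Put $v_0=(a_1+a_3)/2$. For each of the pairs
$$(c,v)=(c_1^+,v_1),\ (c_1^-,v_0),\ (c_3^+,v_0),\ (c_3^-,v_2),\ (c_2^+,v_3),\ (c_2^-,v_4)$$
we add a *connector*. It is the union of the disjoint holomorphic graphs
$$u=c(x)+t\min(1,t/t_0)^{\kappa}\,(v-c(x)),\qquad0\le t\le1 .$$
Here $t_0=\beta|s_j|/(4|v-a_j|)$, and $\kappa$ is the exponent of Lemma 2.2 belonging to $c=c_j^\pm$. Its slices are segments, twisted near $c$ as in $\Sigma$. The segments avoid the open quadrant and meet one another only at $v_0$.

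Over $L/2\le y_j<L+\sqrt L$, let $I_j^0$ be the union of the leaves $F(\cdot,\tau)$ with $\tau$ outside the gap of that end. Define recursively, for all necks at once,
$$\mathcal E^n=\mathcal B\cup\{\text{connectors}\}\cup\bigcup_j\mathsf m_j(I_j^n).$$
Obtain $I_j^{n+1}$ from $I_j^0$ by replacing $F(z,J')$, for every other gap $J'$, by its *filling* $\Theta_{J'}^{-1}(\mathcal E^n)$. Here $\Theta_{J'}$ and $\mathcal E^n$ are those of the end and neck to which $J'$ belongs.

**Lemma 4.1.** *The following hold uniformly in $n$.*

(a) *Each point of $I_j^n$ is $\approx$ a point of $I_j^0$.*

(b) *Below $y_j=L/2$, the fibers of $\Theta_j^{-1}(\mathcal E^n)$ lie in the twisted cone*
$$\mathcal K=\Sigma\big(\{p:\ |p|\le C/\Lambda,\ \operatorname{Im}p\le-c\operatorname{dist}(p,\{p_+,p_-\})\}\big).$$

(c) *Let $P,P'$ be points of one fiber in the fillings of different gaps. There are endpoints $P_0,P_0'$ of these fillings with*
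$$|P-P_0|+|P_0-P_0'|+|P_0'-P'|\le C|P-P'| .$$
*The same holds if $P'=P_0'$ lies in the image of the limit set. In particular, the fillings are disjoint and meet that image only at their endpoints.*

*Proof.* Assertion (a) is trivial for $n=0$. Assume it for $n$. Then $\mathsf m_j(I_j^n)$ is within $o(1)$ of $u=a_j$.

For $j=1,2$ and $y<L/2$, the part of $\mathcal E^n$ seen by $\Theta_j$ is at bounded distance from $a_j$. Apart from the twisting, it lies in a fixed cone to the right of the vertical chord $c_j^-c_j^+$. For $j=3$ and $y>L/2$, it has size $O(\Lambda^3)$ and lies in a fixed cone above the horizontal chord $c_3^+c_3^-$. Now (3.2) gives (b).

By Lemma 2.2(c), assertion (b) implies (a) for $n+1$.

For (c), let $P$ belong to the longer gap, and use its coordinate $q$. By Lemma 2.2(b) and (c), either $|q(P')|\ge c$, or $q(P')\approx\Sigma(p)$ with $\operatorname{Im}p\ge0$. Since $P\in\mathcal K$, the distance $|P-P'|$ dominates the distances from $P$ and $P'$ to the endpoint nearest $P$. The remaining term is negligible by Lemma 2.2(c). ∎

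The same comparison shows that the pieces of $\mathcal E^n$ meet only along their boundary leaves. So where $h\le C$, the set seen by $\Theta_j$ is an arc of leaves, in the order
$$\begin{aligned}
j=1:&\quad c_1^+,\ v_1,\ v_2,\ I_3^n,\ v_0,\ c_1^-;\\
j=2:&\quad c_2^+,\ v_3,\ v_4,\ c_2^-;\\
j=3:&\quad c_3^+,\ v_0,\ I_1^n,\ v_1,\ v_4,\ I_2^n,\ v_3,\ v_2,\ c_3^- .
\end{aligned} \tag{4.1}$$

Fix $\gamma=1/\alpha>1$. The *$\gamma$-variation* of an arc of graphs $f_t$ over a disc is $\sup\sum\|f_{t_{i+1}}-f_{t_i}\|_\infty^\gamma$. Its *slope constant* is $\sup_{t\ne t'}|\nabla\log(f_t-f_{t'})|$.

**Lemma 4.2.** *For large $\ell$, the arcs (4.1) converge uniformly as $n\to\infty$. The limits are arcs of pairwise disjoint holomorphic graphs, with finite $\gamma$-variation and finite slope constant.*

*Proof.* Let $J'$ be a gap of type $j$ with $h\le C$. Over a small hyperbolic disc, the function $x$ on $U_j$ stays within $1/2$ of some point $x_0$. Let $u=f_t(x)$ be the graphs (4.1) over $|x-x_0|\le1$. They satisfy $|f_t-a_j|\le C|s_j|/\Lambda$. By Proposition 3.1, the equation $u(z,q)=f_t(x(z,q))$ has a unique solution $q_t(z)$, and
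$$q_t-q_{t'}=s_j^{-1}\,G\cdot(f_t-f_{t'})(x(z,q_t)),\qquad G=1+o(1). \tag{4.2}$$
Here $s_j/G$ is a divided difference in $q$ of $u-f_{t'}(x)$. Interior estimates for bounded holomorphic functions bound the hyperbolic gradients of $G$ and of $x(z,q_t)$ by $C$. Thus each filling is again an arc of disjoint holomorphic graphs.

*Convergence and variation.* Insert this filling in some $I_i^{n+1}$, where $|\partial u/\partial w|\le C\Lambda^4/L$. By (4.2) and Lemma 2.2(a), distances are multiplied by at most
$$\delta_{J'}=C\Lambda^3h_{J'}^{1-o(1)}/L .$$
Since $\sum|J'|\le2\pi$, we have $\sum h_{J'}\le CL$. Hence
$$\sum_{J'}\delta_{J'}^\gamma\le C\Lambda^{3\gamma}L^{1-\gamma}=o(1).$$
Parametrize each arc (4.1) so that its explicit pieces occupy half of the parameter interval, and insert the fillings by affine changes of parameter. The parametrizations then converge geometrically.

Let $V_n$ be the largest $\gamma$-variation of the arcs (4.1). It is finite for $n=0$, because $F$ is Hölder in $\tau$ with exponent $1-o(1)$ and the explicit pieces have finite length. The replacements change $I_i^0$ by functions supported in disjoint intervals and vanishing at their endpoints. Thus
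$$V_{n+1}\le C_\ell+o(1)V_n,$$
with $C_\ell$ independent of $n$. So $V_n$ is bounded.

*Slopes.* Let $K_n$ be the largest slope constant of the $I_j^n$ over $|y_j-L|\le C$, measured in $w$ and the hyperbolic metric. Proposition 1.2 bounds $K_0$. In the coordinates $(x,u)$ this constant becomes $O((K_n+1)/L)$.

The explicit pieces have finite slope constants. Adjacent pieces are separated by cones, whose angle is uniform at the leaves $c_j^\pm$. So the arcs (4.1) have slope constant at most $C_\ell+CK_n/L$. By (4.2) and $|\nabla\log\mu|\le C$, a bound of the same form holds within each filling.

For leaves in different fillings, add the differences of slopes along the chain in Lemma 4.1(c). This gives $K_{n+1}\le C_\ell+CK_n/L$, so $K_n$ is bounded.

*Disjointness.* The inequalities of Lemma 4.1 pass to the limit. If two parameters give the same point, they therefore lie in the same gap at every stage. The lengths of these nested parameter intervals tend to zero, so the parameters coincide. ∎

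**Theorem 4.3.** *If $X$ has a family of approximate tubes, then for every $\alpha<1$ it contains a Levi-flat hypersurface of class $C^{0,\alpha}$ with Lipschitz foliation.*

*Proof.* Take $\ell$ large and let $\mathcal E=\lim\mathcal E^n$. Over the compact part of $S$ cut off by the circles $y_j=L/2$, let $\mathcal M$ be the union of the image under $F$ of the limit set and of all the sets $\Theta_J^{-1}(\mathcal E)$. Put $M=\Psi(\mathcal M)$. This set is compact.

Where all gaps have $h\le C$, the fibers of $\mathcal M$ are Jordan curves of leaves, by Lemmas 4.1 and 4.2. Further out in an end, $\Theta_j$ is a local biholomorphism. There $\mathcal M$ consists of the filled arc $I_j$ and a copy of part of $\mathcal E$, which meet only along the two leaves $c_j^\pm$.

Near $y=L/2$, in the chart $\Pi'$, the contributions from both sides are the union of $\mathcal B$, the connectors and the three filled arcs. So they match. Elsewhere $\Psi$ is injective.

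Thus $M$ is locally an arc of disjoint holomorphic graphs. The estimates in the proof of Lemma 4.2 give it finite slope constant and finite $\gamma$-variation. Reparametrizing an arc by its $\gamma$-variation makes it Hölder with exponent $1/\gamma=\alpha$. ∎

## 5. Approximate tubes in projective surfaces

Let $\mathcal L$ be a very ample line bundle on $X$, and let $k\in\{1,0,-1\}$ be the sign of $-K_X\cdot\mathcal L$. For $\mathbb{CP}^2$ we have $k=1$. Fix a large integer $r$.

We use curves $Y$ whose singular points all have the local equation
$$z_1(z_2^2-z_1^{2r})=0. \tag{5.1}$$
The branches $z_2=\pm z_1^r$ are the *inputs* $j=1,2$, and $z_1=0$ is the *output*. Let $\tilde Y$ be the normalization, $Z\subset\tilde Y$ the preimage of the singular set, and $N$ the normal bundle of the immersion.

Let $\mathcal N$ be the sheaf of sections of $N(Z)$ which, at each singular point, have the form
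$$(\tau/z_1+O(z_1^r))\,\partial_2\ \text{ on both inputs},\qquad(\tau/z_2+O(z_2^r))\,\partial_1\ \text{ on the output},$$
with a common *residue* $\tau$.

**Lemma 5.1.** *There is such an irreducible curve $Y$, with $m$ singular points, for which $km=-K_X\cdot Y$, the genus of $\tilde Y$ is at least two, and $H^1(\mathcal N)=0$. There are also nonzero sections $\sigma_1,\sigma_2$ of $\mathcal N$, without common zeros in $N(Z)$, such that all residues of $\sigma_1$ are nonzero and all residues of $\sigma_2$ vanish.*

*Proof.* Let $d$ be large. Put $m=d\,|K_X\cdot\mathcal L|$ if $k\ne0$, and $m=d$ if $k=0$. Take a finite map $X\to\mathbb{CP}^2$ given by $\mathcal L$. Choose $m$ unramified points with distinct images in a product of two sets of $O(\sqrt d)$ complex numbers. By including a fixed finite set, arrange that no nonzero holomorphic $2$-form vanishes at all but one of the points.

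Let $\mathcal I$ be the intersection of their maximal ideals raised to a large power depending only on $r$. Polynomials of degree $O(\sqrt d)$ interpolate all jets modulo $\mathcal I$. Hence $\mathcal I$ is $O(\sqrt d)$-regular in the sense of Castelnuovo and Mumford. So $H^1(\mathcal I\mathcal L^d)=0$, and the sections of $\mathcal I\mathcal L^d$ embed the complement of the points.

By Bertini's theorems and the finite determinacy of (5.1), a general section of $\mathcal L^d$ with the jets (5.1) defines an irreducible curve $Y$ with exactly these singularities. Its genus is $\asymp d^2$.

The sheaf $\mathcal I\mathcal O_Y(Y)$ has finite colength in the direct image of $N(-rZ)$, and its $H^1$ injects into $H^2(X,\mathcal O)$. Therefore $h^1(N(-rZ))\le h^0(K_X)$. The dual space $H^0(\tilde Y,K_X(rZ))$ contains $H^0(X,K_X)$, so the two are equal.

The polar part with residue $\tau$ pairs with $g\,dz_1\wedge dz_2$ to give $(1+1-1)\tau g(0)$. By the choice of points, $H^1(\mathcal N)=0$, and this remains true if one residue is required to vanish. Hence a general section $\sigma_1$ has no zero residue. Take for $\sigma_2$ the restriction of a general section of $\mathcal I\mathcal L^d$. ∎

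Fix a smooth tubular map $\operatorname{Exp}$ from a neighborhood of the zero section of $N$ to $X$. Take it holomorphic on the fibers, and given near $Z$ by translation in $z_2$ on the inputs and in $z_1$ on the outputs.

**Lemma 5.2.** *For small $t,b,\alpha_1,\alpha_2$ there is a holomorphic family of deformations of $\tilde Y$ minus small discs about $Z$, whose ends continue as*
$$z_2=\frac{t_*}{z_1}+\alpha_jz_1^{k-1}+z_1^r(\pm1+\cdots),\qquad z_1=\frac{t_*}{z_2}+z_2^r(\cdots). \tag{5.2}$$
*The number $t_*$ depends on the singular point. It and the omitted holomorphic functions vanish when the parameters do. The derivatives of the family in $t$ and $b$ at the origin are $\sigma_1$ and $\sigma_2$.*

*Proof.* The equation for $\operatorname{Exp}(\nu)$ to be a complex curve is holomorphic in the section $\nu$, and near $Z$ it is $\bar\partial\nu=0$. Write $\nu$ as the sum of the principal parts in (5.2), cut off, and a $C^{3/2}$ section of $N(-rZ)$. Regard that section and the numbers $t_*$ as unknowns. The linearization has kernel $H^0(\mathcal N)$ and cokernel $H^1(\mathcal N)=0$. The implicit function theorem applies. ∎

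We now set
$$z_0=e^{-\ell},\qquad t=e^{-10\ell},\qquad T=e^{100\ell},\qquad \epsilon=\frac{2(2z_0)^{r+1-k}}{|a_2-a_1|},\qquad\alpha_j=\epsilon(a_j-a_3).$$
Constants and powers of $\ell$ below may depend on $r$ and $X$. The powers of $T$ that occur are absolute. We take $r$ so large that each of them times $\epsilon^{1/4}$ is exponentially small.

For points $(\tau_i,b_i)$ of the unit ball in $\mathbb C^2$, let $Y_i$ be the curve with parameters $(t+t^2\tau_i,\ t^2b_i,\ \alpha_1,\alpha_2)$. Continue its inputs down to $|z_1|=e^{-6\ell}$ and its outputs down to $|z_2|=e^{-5\ell}$. Let $\tilde Y_i$ be the compact Riemann surface obtained by filling in the coordinate discs.

**Lemma 5.3.** *One can choose at most $\ell^C$ points $(\tau_i,b_i)$ so that $\bigcup Y_i$ has only nodes, with the following properties.*

(a) *The nodes are $\ell^{-4}$-dense in each $\tilde Y_i$. On outputs they satisfy $|z_2|\ge\ell^{-C}$. On inputs they satisfy $|z_1|\ge e^{-\ell/4}$, except for the $r+1-k$ "inner" nodes between the two inputs of one curve, where $|z_1|=(2+o(1))z_0$.*

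(b) *The nodes have disjoint charts $(\zeta_1,\zeta_2)\in\mathbb D^2$ which meet the curves only in the axes. The radius of each axis in $\tilde Y_i$ is at least $\ell^{-C}$ times its distance from $Z$.*

(c) *At an inner node, the chart and its inverse have bounded derivatives with respect to the coordinates*
$$z_1/z_0,\qquad(z_2-t_*/z_1)/z_0^r. \tag{5.3}$$
*At the other nodes their derivatives, in fixed charts of $X$, are bounded by powers of $T$.*

*Proof.* Let $f=-\sigma_2/\sigma_1:\tilde Y\to\mathbb{CP}^1$; it vanishes on $Z$. Choose one point at random in each cell of a grid of mesh $\ell^{-C}$ in the ball. The slopes $\Delta\tau/\Delta b$ from any one point to the others are as dense in $\mathbb{CP}^1$ as any prescribed negative power of $\ell$.

With positive probability, the points are $\ell^{-C'}$-separated, and the slopes from each point are $\ell^{-C'}$-separated from one another, from $0$ and $\infty$, and from the critical values of $f$.

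Over the same part of $\tilde Y$, two curves differ by the section
$$t^2\big(\Delta\tau\,\sigma_1+\Delta b\,\sigma_2+O(t)\big)$$
of $N(Z)$. Its zeros are simple and lie near $f^{-1}(\Delta\tau/\Delta b)$.

Opposite inputs meet where
$$2z_1^{r+1}(1+O(t))+\Delta t_*+\epsilon(a_1-a_2)z_1^k=0 .$$
For the same curve $\Delta t_*=0$, and we get the inner nodes. For different curves $\Delta t_*=t^2(\Delta\tau\operatorname{res}\sigma_1+O(t))$, and we get $r+1$ simple roots with $|z_1|^{r+1}\ge t^2\ell^{-C}$. Where an input overlaps an output, their values of $z_1z_2$ differ by $\Delta t_*$ or by $\alpha_jz_1^k$, up to smaller terms. So they do not meet.

On each curve, all these points are separated by $\ell^{-C}$ times their distance from $Z$. For the charts, take the two defining functions of the graphs and rescale them. ∎

**The size of the tube.** Choose a smooth nowhere vanishing section $s$ of $\Lambda^2TX$ near the regular part of $Y$ which, near $Z$, equals
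$$is_1\epsilon\,z_1^k\,\partial_1\wedge\partial_2\ \text{ on inputs},\qquad-is_3\epsilon\,(t_*/z_2)^k\,\partial_1\wedge\partial_2\ \text{ on outputs}. \tag{5.4}$$
Here $t_*$ is taken for one of the $Y_i$; the others differ by factors $1+O(t)$. The section exists because the orders in (5.4) add up to $(k+k-k)m=-K_X\cdot Y$.

We take $s$ to be $\epsilon e^\psi$ times a fixed section, where $\psi$ is a combination of fixed cutoffs with coefficients $O(\ell)$. Then $\bar\partial\log s$ and its derivatives are $O(\ell)$. On each $Y_i$, modify $s$ in discs of radius $\ell^{-C}$ so that it is holomorphic near the nodes, without changing its values at the nodes.

At a node write $s=s_0\,\partial_{\zeta_1}\wedge\partial_{\zeta_2}$. Then $|s_0|\asymp1/\Lambda$ at inner nodes. At the other nodes $|s_0|$ equals $\epsilon$ up to a power of $T$.

**The surface $S$.** Plumb each node of $\bigcup\tilde Y_i$ by $\zeta_1\zeta_2=s_0/2$. On inputs put $z_1=z_0e^{ix_j}$. On an output put $z_2=z_0'e^{ix_3}$, where $|z_0'|$ is half the distance to the nearest node. Fix $L$ and the argument of $z_0'$ by $z_0z_0'e^{-L}=t_*$, so that $L=9\ell+O(\log\ell)$. Remove the discs $y_j\ge2L$. This defines a connected Riemann surface $S$.

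**Lemma 5.4.** *The hyperbolic metric of $S$ dominates that of each $\tilde Y_i$ punctured at $Z$ and at the nodes. In particular (T1) holds, and $e^\lambda\ge c\ell^3$ in fixed charts of $\tilde Y$.*

*Proof.* The genus is at least two. So in a small coordinate disc, the Schwarz lemma bounds the punctured metric below by $c$ times the metric of the plane with any two of its punctures removed. This gives the two numerical bounds for the punctured metric.

It also shows that at $|\zeta_1|=1/2$ the density in the coordinate $\log\zeta_1$ is at least $c/\log\ell$, and at least $c$ at inner nodes. On this circle the metric of the other branch has density at most $1/\log(1/|s_0|)$, which is smaller.

We may therefore take the maximum of the two metrics on each plumbing annulus (compare the grafting in [Wo]). The result is locally a maximum of metrics of curvature $-1$. By the Ahlfors–Schwarz lemma [Ah], it is at most the hyperbolic metric of $S$. ∎

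**Theorem 5.5.** *Every smooth projective surface has a family of approximate tubes.*

*Proof.* It remains to construct $\Psi$ and $\Pi$ and to check (T2)–(T4).

*Away from the nodes.* On $\tilde Y_i$ choose a connection $\omega$, meaning local functions such that $(p+\omega)dz$ is a covector. Require that it be meromorphic near the nodes and in fixed discs about $Z$. It is to have a simple pole of residue $1$ on one branch of each node and no pole on the other. In the discs about $Z$ it is to equal $1/(2z)$ plus these polar parts. Fixed cutoffs give such an $\omega$, with $\bar\partial\omega$ and its derivatives bounded by $\ell^C$ off the poles; a further cutoff at scale $\ell^{-C}$ makes it meromorphic near the nodes.

Contraction with $s$ maps covectors to normal vectors. Put
$$\Psi=\operatorname{Exp}(\nu),\qquad\nu=s\cdot(p+\omega)+\nu_0,\qquad\bar\partial\nu_0=-(\lambda_z+\omega)\,\bar\partial s-s\,\bar\partial\omega, \tag{5.5}$$
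where $\operatorname{Exp}$ is now centered on $Y_i$.

The right side of the last equation is smooth, vanishes near $Z$ and near the nodes, and is $O(\epsilon T)$. The linearized operator of Lemma 5.2 remains uniformly surjective at $Y_i$. So there is a solution $\nu_0=O(\epsilon T)$ away from $Z$, which near $Z$ has the form $\tau'/z+O(\epsilon Tz^r)$. The residue $\tau'=O(\epsilon T)$ is common to the three branches, and we absorb it into $t_*$, also in (5.3).

At fixed $p$, equation (5.5) gives $\bar\partial\nu=\theta\,\bar\partial s$. Thus the map to the normal bundle induces
$$A=0,\qquad B=-w\,\bar\partial\log s .$$
By Lemma 5.4 this is an $o(1)$-perturbation.

In holomorphic coordinates in which $Y_i$ is an axis, $\operatorname{Exp}(\nu)=(z+O(\nu),\ \nu+O(\nu^2))$. Outside the discs $|\zeta|<|s_0|^{1/4}$ at the nodes, the resulting errors are bounded by $\epsilon^{1/4}$ times a power of $T$. In the fixed discs about $Z$, the map (5.5) is holomorphic.

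*At a node.* Let $\zeta=\zeta_1$ parametrize the branch on which $\omega$ has its pole, and take $p$ relative to $\log\zeta$. For $|\zeta|\asymp|s_0|^{1/4}$, formula (5.5) gives
$$(\log\zeta_1,\ \zeta_1\zeta_2/s_0)\circ\Psi=(\log\zeta,\ \tfrac12+p)+O(|s_0|^{1/4}).$$
The implied constant is bounded at inner nodes and is a power of $T$ at the others.

On the other branch, $s$ acts by $-s_0$, the coordinate $p$ changes sign, and $\omega$ has no pole. We again obtain $\zeta_1\zeta_2/s_0=\frac12+p$, now with $\zeta_2=s_0/(2\zeta)$.

Cut off these errors, and between the two circles define $\Psi$ by
$$\zeta_1=\zeta(1+2p)^{\chi},\qquad\zeta_1\zeta_2=s_0(\tfrac12+p). \tag{5.6}$$
Here $\chi$ is a fixed cutoff function of $\log|\zeta|/\log|s_0|$ that passes from $0$ to $1$.

On this annulus $e^\lambda\asymp1/\log(1/|s_0|)$, and $p=O(e^\lambda)$ for $|w|<3$. So (5.6) is injective and induces an $o(1)$-perturbation. Passing to a uniformizing coordinate multiplies the cutoff errors only by powers of $\log(1/|s_0|)$. This proves (T2).

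*In a neck.* Let $z_2=G(z_1)$ be the equation of the output displaced by $\nu_0$. Thus $z_1G=t_*+O(t\,G^{r+1})$. Define
$$\Pi(x,u)=\big(z_1,\ G(z_1)+\epsilon z_1^{k-1}(u-a_3)\big),\qquad z_1=z_0e^{ix}.$$
Then $\partial_x\wedge\partial_u=i\epsilon z_1^k\,\partial_1\wedge\partial_2$.

On an input with $y_j\le L/2$ we have $|G|\le e^{-4\ell}$. So (5.2), (5.4) and (5.5) give $x=x_j$ and
$$u=a_j+s_jp+O(\ell^Ce^{-y_j}+e^{-cL}).$$
On the output, $\Psi$ displaces $z_1$ by $s_3\epsilon z_1^kp/z_2$ to leading order, and $G'=-z_2/z_1$ to leading order. For $y_3\ge L/90$ this gives the same formula for $u$, together with $x=iL-x_3+O(e^{-cL})$. This proves (T3).

*Injectivity.* In the node charts, injectivity follows from the formulas above. Outside them, different curves are at distance at least $t^2\ell^{-C}$, while the displacements are at most $\epsilon$ times a power of $T$.

The two inputs of one curve are at distance $\asymp|z_1|^r+\epsilon\Lambda^2|z_1|^{k-1}$ outside the inner charts. For $|z_1|\le e^{-\ell/2}$ their displacements, apart from the common term $\tau'/z_1$, are $O(\epsilon\Lambda|z_1|^{k-1})$. For larger $|z_1|$ the displacements are exponentially smaller than $|z_1|^r$.

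On the image of $\Pi$ we have $z_1z_2=t_*+O(t^3)$, which separates the necks of different curves. Within one neck, the inputs and the output are separated by $|z_1|$. This proves (T4). ∎

## 6. Proof of Theorem 1

*Proof of Theorem 1.* By Theorem 5.5, $X$ has a family of approximate tubes. Theorem 4.3 gives a compact Levi-flat hypersurface of class $C^{0,\alpha}$ with Lipschitz foliation. Take one of its connected components. ∎

**Corollary 6.1.** *For every $\delta>0$, the plane $\mathbb{CP}^2$ is divided into two Stein domains by a closed three-manifold of Hausdorff dimension less than $3+\delta$, carrying a Lipschitz foliation by holomorphic curves without compact leaves.*

*Proof.* The hypersurface $M$ of Theorem 1 has Hausdorff dimension at most $2+1/\alpha$. Since $\mathbb{CP}^2$ is simply connected, $M$ is orientable and its complement has two components. They are locally pseudoconvex, because $M$ is locally a closed union of holomorphic graphs. A locally pseudoconvex proper subdomain of $\mathbb{CP}^2$ is Stein [Ta].

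A compact leaf would be two-sided in $M$ and could be pushed off itself. This contradicts the positivity of its self-intersection. ∎
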